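# Tight Inapproximability for Routing with Convex Costs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of connecting terminal pairs by paths so as to minimize $\sum_e f(x_e)$, where $x_e$ is the load of edge $e$ and $f$ is convex. It captures minimum-power routing and the social optimum of atomic network congestion games. For every fixed $f$, we show that improving on the ratio of randomized rounding by any constant is NP-hard, in directed acyclic and in undirected graphs, even with unit demands and identical edges. For $f(x)=x^\alpha$ the threshold is the fractional Bell number $B_\alpha$. In particular, it is $2$ for congestion games with affine latencies. Such tight bounds were known for games whose strategies are arbitrary sets of resources (Paccagnan and Gairing, EC '21), but not for networks. We also give a randomized polynomial-time reduction from *every* explicitly given game with convex costs to an acyclic network. It preserves the optimal cost up to a factor $1\pm\epsilon$, and the optimal congestion exactly. Consequently, directed congestion minimization has no $o(\log N/\log\log N)$-approximation unless $\mathsf{NP}=\mathsf{ZPP}$. This removes the superpolynomial-time hypothesis from the bound of Chuzhoy, Guruswami, Khanna, and Talwar (STOC '07).

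## 1 Introduction

The cost of a network link typically grows faster than the traffic it carries. Travel times rise as roads fill up (Rosenthal, 1973), and the power drawn by a router is superlinear in its speed (Andrews et al., 2012). A planner who must assign a single path to each user therefore faces a convex objective over integral multicommodity flows.

The standard algorithm solves a fractional relaxation and lets every user sample a path independently (Raghavan and Thompson, 1987). When a load of $x$ costs $x^\alpha$, its approximation ratio is the $\alpha$-th moment of a Poisson variable of mean one (Bampis et al., 2013; Makarychev and Sviridenko, 2018). The loss is substantial: a factor of $2$ for quadratic costs, and of $52$ for the total delay under quartic latencies. Can an algorithm that coordinates the users do better?

Paccagnan and Gairing (2024) answered this negatively for congestion games in which a strategy may be an arbitrary set of resources. They note that their algorithms extend to networks, but their lower bound relies on the freedom to choose the strategies. Paths allow no such freedom: when two routes share an edge, a user can arrive on one and leave on the other. On networks the problem is strongly NP-hard, and it is inapproximable if the cost functions are chosen adversarially (Meyers and Schulz, 2012). To our knowledge, the threshold was not known for any fixed $\alpha>1$. We determine it for every convex cost.

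**Background.** A *cost function* is a map $f:\mathbb Z_{\ge0}\to\mathbb R_{\ge0}$ with $f(0)=0$ whose increments $f(x+1)-f(x)$ are nondecreasing. A *routing instance* consists of a directed or undirected graph, a cost function $f_e$ for each edge, and a terminal pair for each player. A routing gives each player a simple path between its terminals. If $x_e$ paths use edge $e$, the *cost* of the routing is $\sum_e f_e(x_e)$ and its *congestion* is $\max_e x_e$. The social cost of a network congestion game with latencies $\ell_e$ corresponds to $f_e(x)=x\ell_e(x)$.

**The Poisson ratio.** For a cost function with $f(1)>0$, let

$$\rho_f:=\sup_{x\in\{1,2,\dots\}}\frac{\mathbb E\, f(\mathrm{Poi}(x))}{f(x)}\in[1,\infty].$$

Randomized rounding is a $\rho_f$-approximation (Proposition 2.2). For $f(x)=x^\alpha$, Minkowski's inequality shows that the supremum is attained at $x=1$. In that case $\rho_f$ is the fractional Bell number $B_\alpha=e^{-1}\sum_{k\ge1}k^\alpha/k!$. For example, $B_2=2$, $B_3=5$, $B_4=15$, and $B_5=52$.

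### 1.1 Our results

Our first result is that the Poisson ratio is optimal on networks.

**Theorem 1.1.** *Fix a cost function $f$ with $f(1)>0$ and a constant $1\le\rho<\rho_f$. It is NP-hard to approximate the minimum cost of a routing within a factor $\rho$, even when every edge has cost function $f$. This holds both for directed acyclic graphs and for undirected graphs.*

The algorithm of Makarychev and Sviridenko (2018) achieves $(1+\epsilon)B_\alpha$ even with arbitrary demands and edge weights. Theorem 1.1 thus settles their more general problem as well.

**Corollary 1.2.** *For every real $\alpha>1$, the approximation threshold of minimum-power routing with exponent $\alpha$ is $B_\alpha$, unless $\mathsf P=\mathsf{NP}$. For the social optimum of network congestion games whose latencies are polynomials of degree at most $d$ with nonnegative coefficients, it is $B_{d+1}$.*

**Tolls.** Paccagnan and Gairing (2024) efficiently compute load-dependent tolls under which every correlated equilibrium has social cost at most $B_{d+1}+\epsilon$ times the optimum. Here tolls affect incentives but do not count toward the social cost. Network structure does not permit better tolls.

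**Corollary 1.3.** *Fix an integer $d\ge1$ and $\rho<B_{d+1}$. Unless $\mathsf P=\mathsf{NP}$, no polynomial-time algorithm computes, for every acyclic network with latencies $x^d$, load-dependent tolls under which all correlated equilibria have expected social cost at most $\rho$ times the optimum.*

**Networks simulate arbitrary games.** Call a congestion game *explicit* if its strategies are listed as sets of resources. Write $\mathrm{OPT}$ for the minimum cost and $\mathrm{cong}$ for the minimum congestion. The next theorem transfers any hardness gap from explicit games to networks, including gaps that grow with the input.

**Theorem 1.4.** *There is a randomized algorithm that, given an explicit game $G$ with convex costs and $\epsilon\in(0,1)$, runs in time $\mathrm{poly}(|G|,1/\epsilon)$ and outputs a number $\gamma>0$ and a routing instance $\mathcal N$ on a directed acyclic graph. Each arc is free or has one of the cost functions of $G$. Moreover:*

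1. *With probability at least $9/10$, $\;|\gamma\,\mathrm{OPT}(\mathcal N)-\mathrm{OPT}(G)|\le\epsilon\,\mathrm{OPT}(G)$.*
2. *Always $\mathrm{cong}(\mathcal N)\le\max\{1,\mathrm{cong}(G)\}$, and equality holds with probability at least $9/10$.*

**Congestion minimization.** Randomized rounding approximates the minimum congestion in an $N$-vertex graph within $O(\log N/\log\log N)$. Chuzhoy et al. (2007) proved a matching lower bound for directed graphs, assuming that NP has no randomized algorithms running in time $n^{O(\log\log n)}$. We obtain the same bound through a polynomial-time reduction.

**Theorem 1.5.** *There is a constant $\beta>0$ such that, unless $\mathsf{NP}=\mathsf{ZPP}$, no polynomial-time algorithm approximates the minimum congestion in $N$-vertex directed acyclic graphs within $\beta\log N/\log\log N$. The same holds for randomized algorithms unless $\mathsf{NP}\subseteq\mathsf{BPP}$.*

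### 1.2 Technical approach

The obvious way to turn a game into a network is to make each resource an arc and to thread one path, which we call a *lane*, through the resources of each strategy. This fails for two reasons. A player can switch between two of its own lanes where they overlap, and it can travel along the lanes of other players.

We first replace the game by a *lift*, built on a system of points and lines. Copies of players live on lines, and copies of resources live on points. If players have $q$ strategies, then $q$ copies of each player pass through every point. At that point they are matched to the $q$ strategies by a random shift, and each copy can use the local resource only through the strategy matched to it. The lanes of a copy are then disjoint, which removes the first problem.

If all copies of each player agree, the loads are those of the original game. If they disagree, the random shift preserves the mean load and adds spread, which a convex cost penalizes. We never need to enforce consistency between different points. Each point sees its own distribution over profiles of the original game, and each such distribution costs at least the optimum. Since the resource at a point is random, a union bound makes this argument valid for all profiles at once.

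This analysis requires only that points far outnumber lines. We can therefore choose the geometry solely to remove the second problem. Lines in a three-dimensional grid, with directions in convex position, exclude all unintended directed paths at polynomial size. For undirected graphs we use a system of large girth. When the original game has bounded degree, one system of constant size serves all inputs, and the reduction becomes deterministic.

### 1.3 Further related work

**Optimizing congestion games.** Roughgarden (2014) proved a lower bound of $(\Omega(d))^{d/2}$ for latencies of degree $d$. He also introduced the transfer from hardness of approximation to the price of anarchy that Corollary 1.3 uses. The explicit game in Lemma 4.1 is a variant of the construction of Paccagnan and Gairing (2024), which builds on the partition systems of Feige (1998). We reprove it because we need bounded degrees. Poisson ratios also govern concave coverage problems (Dudycz et al., 2020; Barman et al., 2021).

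**Hardness of routing.** For directed congestion, Chuzhoy and Naor (2006) proved an $\Omega(\log\log N)$ bound and Andrews and Zhang (2008) an $\Omega(\log^{1-\epsilon}N)$ bound. Like the tight bound of Chuzhoy et al. (2007), both rest on superpolynomial-time hypotheses. Excluding unintended directed paths by vector labels is an idea of Andrews and Zhang (2008) and Chuzhoy et al. (2007). Directions in convex position go back to Behrend (1946), and were used to force unique paths by Hesse (2003) and by Coppersmith and Elkin (2006). Using girth in undirected routing reductions is due to Andrews (2004) and Andrews and Zhang (2007). Our union bound resembles the random sparsification of Trevisan (2001). The new ingredient is the lift, which lets these tools act on any convex game with an arbitrarily small loss in the gap.

## 2 Preliminaries

**Explicit games.** An explicit game $G$ has players $[n]=\{1,\dots,n\}$ and a set $R$ of $m$ resources with cost functions $f_e$. Player $i$ has strategies $S_{i,\sigma}\subseteq R$ indexed by $\sigma\in\mathbb Z_q$. By repeating strategies, we may use the same $q$ for all players. A cost function given by a finite table is extended linearly.

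In a profile $\boldsymbol\sigma\in\mathbb Z_q^n$, the load of $e$ is $|\{i:e\in S_{i,\sigma_i}\}|$. Cost and congestion are defined as for routings. A player and a resource are *adjacent* if the resource lies in some strategy of the player. This defines the bipartite *incidence graph* of $G$, and the *degree* of $G$ is the maximum degree of that graph.

The following standard fact is used in both the upper and the lower bound. All proofs not given in the text appear in Appendix A.

**Claim 2.1 (Bernoulli variables are cheapest).** *Let $Y_1,\dots,Y_k$ be independent nonnegative integer random variables with means at most $1$. Let $X_1,\dots,X_k$ be independent Bernoulli variables with the same means. Then $\mathbb E f(\sum_iX_i)\le\mathbb E f(\sum_iY_i)$ for every cost function $f$.*

**Proposition 2.2** (cf. Bampis et al., 2013; Makarychev and Sviridenko, 2018; Paccagnan and Gairing, 2024). *If the edge costs are given by rational tables and satisfy $\rho_{f_e}\le\rho<\infty$, then a routing of cost at most $\rho\cdot\mathrm{OPT}$ can be found in polynomial time.*

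Irrational costs such as $x^\alpha$ are handled by numerical approximation, at the price of a factor $1+\epsilon$.

**Label cover.** An instance has left vertices $U$, right vertices $V$, an alphabet $\Sigma$, and a multiset of constraints. Each constraint $\pi$ has a left endpoint $u(\pi)$ and a right endpoint, and is a partial map $\Sigma\to\Sigma$. A labeling of $U\cup V$ satisfies $\pi$ if $\pi$ maps the label of its left endpoint to the label of its right endpoint. The *value* is the largest fraction of constraints that a labeling satisfies. We assume that no vertex is isolated.

**Theorem 2.3** (Arora et al., 1998; Raz, 1998; Feige, 1998). *For every constant $\delta>0$, it is NP-hard to distinguish value $1$ from value at most $\delta$. This holds for instances whose alphabet size and degrees are bounded by a constant, and whose right vertices all have the same degree.*

**Theorem 2.4** (Dinur and Steurer, 2014, building on Moshkovitz and Raz, 2010). *For every constant $a>0$, given an instance of size $N_0$ with alphabet size at most $N_0$, it is NP-hard to distinguish value $1$ from value at most $(\log N_0)^{-a}$.*

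Constraint weights, if present, can be replaced by parallel constraints. This increases the size polynomially and at most doubles the soundness error, both of which a larger $a$ absorbs.

We will examine $k$ constraints at a time, placed in *slots* $1,\dots,k$. Let $\Sigma'=\Sigma\cup\{\bot_1,\dots,\bot_k\}$. Put $\pi^{(j)}(\sigma)=\pi(\sigma)$ if this is defined, and $\pi^{(j)}(\sigma)=\bot_j$ otherwise. We use soundness in the following form.

**Lemma 2.5 (Disagreement).** *Suppose the value is at most $\delta$, and fix $\sigma_1,\dots,\sigma_k:U\to\Sigma$. Draw $v\in V$ with probability proportional to its degree. Then draw constraints $\pi_1,\dots,\pi_k$ at $v$ so that, for $j\ne l$, the pair $(\pi_j,\pi_l)$ takes each value with probability at most $4/\deg(v)^2$. With probability at least $1-2k^2\delta$, the $k$ symbols $\pi_j^{(j)}(\sigma_j(u(\pi_j)))$ are pairwise distinct.*

## 3 From explicit games to networks

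Section 3.1 defines the lift and shows that it preserves the optimum. Section 3.2 draws the lift as a network. Sections 3.3 and 3.4 supply the geometries for the directed and undirected cases.

### 3.1 The lift

Fix colorings $\chi:[n]\to[A]$ and $\psi:R\to[C]$ with two properties: players adjacent to a common resource have distinct colors, and so do resources adjacent to a common player. A *type* is a pair $(a,k)\in[A]\times\mathbb Z_q$. There are $r:=Aq$ types.

**Definition 3.1 (Arrangement).** An *arrangement* consists of a finite, linearly ordered set $P$ of *points* and, for each type, a partition of $P$ into *lines* of that type. We write $\Lambda$ for the set of all lines, regarding lines of different types as distinct. A *table* $T$ assigns to each point $p$ an element $T(p)=(\kappa(p),h(p))$ of $\Omega:=[C]\times\mathbb Z_q^A$.

**Definition 3.2 (Lift).** The explicit game $G^T$ is defined as follows.

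- Its players are the pairs $(i,\lambda)$, where $\lambda$ is a line of type $(\chi(i),k)$ for some $k$.
- Its resources are the pairs $(e,p)$ with $\psi(e)=\kappa(p)$. The cost function of $(e,p)$ is $f_e$.
- If $\lambda$ has type $(\chi(i),k)$, then strategy $\sigma$ of $(i,\lambda)$ consists of the resources $(e,p)$ such that
$$p\in\lambda,\qquad e\in S_{i,\sigma},\qquad \sigma=k+h_{\chi(i)}(p).$$

The last equation determines $\sigma$ from $p$. Together with the properties of the colorings, this gives three facts.

- **(L1)** The strategies of a player of $G^T$ are pairwise disjoint.
- **(L2)** The resources adjacent to $(i,\lambda)$ lie over distinct points of $\lambda$.
- **(L3)** The players adjacent to $(e,p)$ lie over distinct lines through $p$. In particular, all loads are at most $r$.

We next describe the pseudorandomness required of the table. A *test* $\theta$ consists of a color $\kappa_0\in[C]$, a cost function $\varphi$, and sets $U_1,\dots,U_A\subseteq\mathbb Z_q$. For $(\kappa,h)\in\Omega$ and $y\in\mathbb Z_q^{[A]\times\mathbb Z_q}$, put

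$$F_\theta((\kappa,h),y):=C\cdot\mathbf 1[\kappa=\kappa_0]\cdot\varphi\big(|\{(a,k):y_{a,k}=k+h_a\text{ and }y_{a,k}\in U_a\}|\big).$$

For $z:\Lambda\to\mathbb Z_q$, let $z|_p$ list, by type, the values of $z$ on the $r$ lines through $p$. We call $T$ *$\delta$-accurate* for $\theta$ if

$$\big|\mathbb E_p F_\theta(T(p),z|_p)-\mathbb E_p\mathbb E_\omega F_\theta(\omega,z|_p)\big|\le\delta\qquad\text{for every }z:\Lambda\to\mathbb Z_q,$$

where $p\in P$ and $\omega\in\Omega$ are uniform.

**Lemma 3.3 (Sampling).** *Let $\Theta$ be a finite set of tests, each with $\varphi(r)\le M$. If*

$$\frac{|P|}{|\Lambda|}\ge\Big(\frac{CM}{\delta}\Big)^2\ln(8q|\Theta|),\tag{1}$$

*then a uniformly random table is $\delta$-accurate for all of $\Theta$ with probability at least $9/10$.*

Each resource $e$ of $G$ defines a test $\theta_e$ with $\kappa_0=\psi(e)$ and $\varphi=f_e$. If $e$ is adjacent to a player $i$ of color $a$, then $i$ is unique and we set $U_a=\{\sigma:e\in S_{i,\sigma}\}$. Otherwise we set $U_a=\emptyset$. The *diagonal* of a profile $\boldsymbol\sigma$ of $G$ is the profile of $G^T$ in which every $(i,\lambda)$ plays $\sigma_i$.

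**Lemma 3.4 (The lift preserves the optimum).** *For every table, the load of $(e,p)$ in the diagonal of $\boldsymbol\sigma$ equals the load of $e$ in $\boldsymbol\sigma$. If $T$ is $\delta$-accurate for every $\theta_e$, then the following also hold.*

- *Completeness: the diagonal $\boldsymbol\tau$ of any $\boldsymbol\sigma$ satisfies $\frac C{|P|}\mathrm{cost}(\boldsymbol\tau)\le\mathrm{cost}(\boldsymbol\sigma)+\delta m$.*
- *Soundness: every profile $\boldsymbol\tau$ of $G^T$ satisfies $\frac C{|P|}\mathrm{cost}(\boldsymbol\tau)\ge\mathrm{OPT}(G)-\delta m$.*

### 3.2 The lane network

For each resource $\xi$ of $G^T$, create a *resource arc* $\xi^-\to\xi^+$. For each player $w$ of $G^T$, create terminals $s_w$ and $t_w$. For each strategy of $w$, list its resources $\xi_1,\dots,\xi_k$ in the order of their points, which are distinct by (L2). Then add new arcs

$$s_w\to\xi_1^-,\qquad \xi_1^+\to\xi_2^-,\qquad\dots,\qquad \xi_k^+\to t_w.$$

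An empty strategy gets a single arc $s_w\to t_w$. These arcs are *connectors*, and $w$ is their *owner*. Together with the resource arcs of $\xi_1,\dots,\xi_k$, they form the *lane* of the strategy.

The network is acyclic, and every connector belongs to exactly one lane. Routings along lanes correspond to profiles of $G^T$. What remains is to control the other paths.

### 3.3 Acyclic networks

Number the types $1,\dots,r$. The *grid arrangement* with parameter $L$ has point set $P=[L]\times[rL]\times[r^2L]$, ordered lexicographically. Its lines of type $j$ are the nonempty intersections of $P$ with the cosets of $\mathbb Z\cdot(1,j,j^2)$.

**Lemma 3.5 (No unintended paths).** *The grid arrangement satisfies $|P|/|\Lambda|\ge L/(4r)$. For every table and every player $w$, each directed path from $s_w$ to $t_w$ is a lane of $w$.*

With free connectors, the network is therefore equivalent to $G^T$. A polynomially large $L$ suffices for (1), and Theorem 1.4 follows. Costs of very different magnitudes require a truncation argument, which appears in Appendix A.2.

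### 3.4 Undirected networks

The *girth* of an arrangement is the girth of its point–line incidence graph.

**Lemma 3.6 (Large girth).** *For all $r,L,g$, there is an arrangement of girth greater than $g$ with point set $[L]\times H$, for some finite set $H$, in which every line has exactly one point with each first coordinate. In particular, $|P|/|\Lambda|=L/r$. The incidence graph of any lift over this arrangement also has girth greater than $g$.*

We order these points by first coordinate, breaking ties arbitrarily.

Girth alone is not enough, because two lanes of the same player form a short undirected cycle. Another player could bypass a resource arc by walking around that cycle. Such a detour passes through a source, so we make sources expensive to cross. For integers $K,K'\ge2$, the *subdivided lane network* replaces each resource arc by a path of $K$ arcs, and the first connector of each lane by a path of $K'$ arcs. A simple path between terminals uses each subdivided arc entirely or not at all.

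**Lemma 3.7 (Detours are long).** *Use the arrangement of Lemma 3.6 with $g=2LK'$. Let $W$ be a simple undirected path from $s_w$ to $t_w$ in the subdivided lane network, and let $\nu(W)$ count its edges that lie on connectors. Then $w$ has a strategy such that $W$ traverses all but at most $\nu(W)/K'$ of its resources. If $W$ is a directed path, then it is a lane of $w$.*

We choose $K$ so that the ordinary connectors are negligible, then $K'$ so that detours do not pay, and then $L$ so that the first connectors are negligible too. The girth is chosen last, which is possible because (1) does not involve it.

**Theorem 3.8.** *Fix a cost function $f$ with $f(1)>0$, integers $\Delta,q\ge1$, and $\eta\in(0,1)$. There is a deterministic polynomial-time algorithm for the following task. Its input is an explicit game $G$ of degree at most $\Delta$, with $q$ strategies per player and cost function $f$ on all $m$ resources. Its output is a rational $\gamma>0$ and a routing instance $\mathcal N$ on a directed acyclic graph, with cost function $f$ on every arc, such that*

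$$\mathrm{OPT}(G)-\eta m\;\le\;\gamma\,\mathrm{OPT}(\overline{\mathcal N})\;\le\;\gamma\,\mathrm{OPT}(\mathcal N)\;\le\;\mathrm{OPT}(G)+\eta m.$$

*Here $\overline{\mathcal N}$ is the underlying undirected instance. Every player has exactly $q$ directed paths in $\mathcal N$.*

## 4 Inapproximability of routing

By Section 3, it suffices to construct hard explicit games. In both constructions below, the players are the pairs $(u,j)$ of a left vertex and a slot, and their strategies are indexed by $\Sigma$. A profile is thus a tuple of labelings $\sigma_1,\dots,\sigma_k$, as in Lemma 2.5.

### 4.1 Convex costs

Fix integers $x,D\ge1$ and an instance from Theorem 2.3. Use $k=xD$ slots, and identify slot $j$ with a pair $(b_j,d_j)\in[x]\times[D]$. There is one resource for each tuple

$$(v;\ \pi_1,\dots,\pi_k;\ \omega_1,\dots,\omega_x),$$

where $v\in V$, the $\pi_j$ are constraints at $v$ (repetitions allowed), and the $\omega_b$ are functions $\Sigma'\to[D]$. This resource belongs to strategy $\sigma$ of player $(u,j)$ if and only if

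$$u=u(\pi_j)\qquad\text{and}\qquad\omega_{b_j}\big(\pi_j^{(j)}(\sigma)\big)=d_j.$$

Every resource has cost function $f$.

**Lemma 4.1.** *For fixed $x,D,\delta$, this game has polynomial size and bounded degree. If the label cover instance has value $1$, some profile puts load exactly $x$ on every resource. If it has value at most $\delta$, then*

$$\mathrm{OPT}(G)\ge(1-2k^2\delta)\,m\;\mathbb E f(\mathrm{Bin}(xD,1/D)).$$

The binomial distribution tends to $\mathrm{Poi}(x)$ as $D$ grows. Combining Lemma 4.1 with Theorem 3.8 gives Theorem 1.1.

### 4.2 Maximum congestion

Take an instance from Theorem 2.4 with $a=3$ and $N_0$ large, and use $k=c:=\lfloor\log N_0/\log\log N_0\rfloor$ slots. Listing all tuples of constraints and all functions would now take superpolynomial time. We replace both by universal hashing (Carter and Wegman, 1979; Fredman et al., 1984).

Choose a prime $Q\in[2N_0,4N_0]$ and identify $\Sigma'$ with a subset of $\{0,\dots,Q-1\}$. Let $\mathcal H$ consist of the $Q^2$ affine maps modulo $Q$, with values in $\{0,\dots,Q-1\}$. Number the constraints at each $v$ from $0$ to $\deg(v)-1$. There is one resource for each tuple

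$$(v;\ \phi,\phi';\ y_1,\dots,y_c),$$

where $v\in V$, $\phi,\phi'\in\mathcal H$, and $y_1,\dots,y_c\in\{0,\dots,c^2-1\}$ are pairwise distinct. Let $\pi_j$ be constraint number $\phi(j)\bmod\deg(v)$ at $v$. The resource belongs to strategy $\sigma$ of player $(u,j)$ if and only if

$$u=u(\pi_j)\qquad\text{and}\qquad\phi'\big(\pi_j^{(j)}(\sigma)\big)\bmod c^2=y_j.$$

**Lemma 4.2.** *This game can be constructed in time polynomial in $N_0$. If the label cover instance has value $1$, then $\mathrm{cong}(G)\le1$. If it has value at most $(\log N_0)^{-3}$, then $\mathrm{cong}(G)\ge c$.*

Theorem 1.4 carries this gap to a network of polynomial size, which gives Theorem 1.5.

## 5 Conclusions and future research

Randomized rounding is optimal for routing with any fixed convex cost, in directed and in undirected graphs. More generally, acyclic networks are as hard to optimize as arbitrary explicit games with convex costs.

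Our reduction for congestion minimization is randomized, and we do not obtain Theorem 1.5 from $\mathsf P\ne\mathsf{NP}$ alone. A deterministic polynomial-time construction of accurate tables for the grid arrangement would suffice. It would also be interesting to determine the thresholds for planar networks, which our constructions do not address.

## References

- M. Andrews. Hardness of buy-at-bulk network design. *FOCS*, 2004.
- M. Andrews, A. Fernández Anta, L. Zhang, and W. Zhao. Routing for power minimization in the speed scaling model. *IEEE/ACM Trans. Networking*, 2012.
- M. Andrews and L. Zhang. Hardness of the undirected congestion minimization problem. *SIAM J. Comput.*, 2007.
- M. Andrews and L. Zhang. Almost-tight hardness of directed congestion minimization. *J. ACM*, 2008.
- S. Arora, C. Lund, R. Motwani, M. Sudan, and M. Szegedy. Proof verification and the hardness of approximation problems. *J. ACM*, 1998.
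- E. Bampis, A. Kononov, D. Letsios, G. Lucarelli, and M. Sviridenko. Energy efficient scheduling and routing via randomized rounding. *FSTTCS*, 2013.
- S. Barman, O. Fawzi, and P. Fermé. Tight approximation guarantees for concave coverage problems. *STACS*, 2021.
- F. Behrend. On sets of integers which contain no three terms in arithmetical progression. *PNAS*, 1946.
- J. L. Carter and M. Wegman. Universal classes of hash functions. *J. Comput. Syst. Sci.*, 1979.
- J. Chuzhoy, V. Guruswami, S. Khanna, and K. Talwar. Hardness of routing with congestion in directed graphs. *STOC*, 2007.
- J. Chuzhoy and J. Naor. New hardness results for congestion minimization and machine scheduling. *J. ACM*, 2006.
- D. Coppersmith and M. Elkin. Sparse sourcewise and pairwise distance preservers. *SIAM J. Discrete Math.*, 2006.
- I. Dinur and D. Steurer. Analytical approach to parallel repetition. *STOC*, 2014. arXiv:1305.1979.
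- S. Dudycz, P. Manurangsi, J. Marcinkowski, and K. Sornat. Tight approximation for proportional approval voting. *IJCAI*, 2020.
- U. Feige. A threshold of ln n for approximating set cover. *J. ACM*, 1998.
- M. Fredman, J. Komlós, and E. Szemerédi. Storing a sparse table with O(1) worst case access time. *J. ACM*, 1984.
- W. Hesse. Directed graphs requiring large numbers of shortcuts. *SODA*, 2003.
- A. X. Jiang and K. Leyton-Brown. Polynomial-time computation of exact correlated equilibrium in compact games. *Games Econ. Behav.*, 2015.
- K. Makarychev and M. Sviridenko. Solving optimization problems with diseconomies of scale via decoupling. *J. ACM*, 2018. arXiv:1404.3248.
- C. Meyers and A. Schulz. The complexity of welfare maximization in congestion games. *Networks*, 2012.
- D. Moshkovitz and R. Raz. Two-query PCP with subconstant error. *J. ACM*, 2010.
- D. Paccagnan and M. Gairing. In congestion games, taxes achieve optimal approximation. *Operations Research*, 2024. Preliminary version in *EC*, 2021. arXiv:2105.07480.
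- P. Raghavan and C. Thompson. Randomized rounding: a technique for provably good algorithms and algorithmic proofs. *Combinatorica*, 1987.
- R. Raz. A parallel repetition theorem. *SIAM J. Comput.*, 1998.
- R. Rosenthal. A class of games possessing pure-strategy Nash equilibria. *Int. J. Game Theory*, 1973.
- T. Roughgarden. Barriers to near-optimal equilibria. *FOCS*, 2014.
- L. Trevisan. Non-approximability results for optimization problems on bounded degree instances. *STOC*, 2001.

## A Omitted proofs

We repeatedly use that a cost function is nondecreasing and satisfies $f(x)\ge xf(1)$.

### A.1 Proofs from Section 2

**Proof of Claim 2.1.** For integers $b,y\ge0$, convexity gives

$$f(b+y)\ge f(b)+y\,(f(b+1)-f(b)),$$

with equality for $y\in\{0,1\}$. Hence $\mathbb E f(b+Y_i)\ge\mathbb E f(b+X_i)$ for every $b$. Replace the $Y_i$ by the $X_i$ one at a time, conditioning on the sum of the other variables. ∎

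**Proof of Proposition 2.2.** Let $\bar f_e$ be the piecewise linear interpolation of $f_e$. Minimize $\sum_e\bar f_e(\mu_e)$ over fractional routings, where $\mu_e$ is the fractional load. This is a linear program whose value is at most $\mathrm{OPT}$. Decompose each player's flow into simple paths. Discarding cycles does not increase any load. Now sample one path per player independently.

By Claim 2.1 with Poisson variables $Y_i$, the expected cost of $e$ is at most $\Phi_e(\mu_e)$, where $\Phi_e(\mu):=\mathbb E f_e(\mathrm{Poi}(\mu))$. This function is finite because $\rho<\infty$. Termwise differentiation shows that $\Phi_e''(\mu)$ is the expected second difference of $f_e$ at $\mathrm{Poi}(\mu)$, so $\Phi_e$ is convex. Since $\Phi_e\le\rho f_e$ at all nonnegative integers, we get $\Phi_e\le\rho\bar f_e$ everywhere. The expected total cost is therefore at most $\rho\cdot\mathrm{OPT}$.

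The distribution of each load can be computed by dynamic programming, so the method of conditional expectations makes the algorithm deterministic. ∎

**Proof of Lemma 2.5.** Fix $j\ne l$. The symbols in slots $j$ and $l$ can coincide only if both lie in $\Sigma$.

Suppose first that $\pi_j$ and $\pi_l$ are independent and uniform at $v$. Label $U$ by $\sigma_j$. Label each right vertex by $\pi(\sigma_l(u(\pi)))$ for a uniformly random constraint $\pi$ at that vertex, using an arbitrary label if this is undefined. The expected fraction of satisfied constraints is at least the probability that the two symbols coincide. That probability is thus at most $\delta$.

Under the distribution in the lemma, it is at most $4\delta$. A union bound over the $\binom k2$ pairs completes the proof. ∎

### A.2 Proofs from Section 3

**Proof of Lemma 3.3.** Fix $\theta$ and $z$. The variables $F_\theta(T(p),z|_p)$, for $p\in P$, are independent and lie in $[0,CM]$. By Hoeffding's inequality and (1), their average deviates from its mean by more than $\delta$ with probability at most

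$$2\exp\big(-2\delta^2|P|/(CM)^2\big)\le2\,(8q|\Theta|)^{-2|\Lambda|}.$$

There are $|\Theta|\,q^{|\Lambda|}$ pairs $(\theta,z)$, so the total failure probability is at most $1/32$. ∎

**Proof of Lemma 3.4.** Let $\boldsymbol\tau$ be a profile of $G^T$. For a point $p$, let $y^p_{i,k}$ be the strategy of $(i,\lambda)$, where $\lambda$ is the line of type $(\chi(i),k)$ through $p$. For $h\in\mathbb Z_q^A$, define

$$Y^p_{i,e}(h):=\big|\{k\in\mathbb Z_q:\ y^p_{i,k}=k+h_{\chi(i)}\text{ and }e\in S_{i,y^p_{i,k}}\}\big|.$$

By Definition 3.2, the load of a resource $(e,p)$ is $\sum_iY^p_{i,e}(h(p))$.

If $\boldsymbol\tau$ is the diagonal of $\boldsymbol\sigma$, then exactly one $k$ satisfies $\sigma_i=k+h_{\chi(i)}$. In that case

$$Y^p_{i,e}(h)=\mathbf 1[e\in S_{i,\sigma_i}]\qquad\text{for all }p\text{ and }h,\tag{2}$$

which proves the first assertion.

Return to a general $\boldsymbol\tau$. For each $e$, define $z^e:\Lambda\to\mathbb Z_q$ as follows. If $\lambda$ has type $(a,k)$ and $e$ is adjacent to a player $i$ of color $a$, let $z^e(\lambda)$ be the strategy of $(i,\lambda)$. Otherwise let $z^e(\lambda)=0$. Then

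$$F_{\theta_e}((\kappa,h),z^e|_p)=C\cdot\mathbf 1[\kappa=\psi(e)]\cdot f_e\Big(\sum_iY^p_{i,e}(h)\Big).$$

Apply accuracy to each pair $(\theta_e,z^e)$ and sum over $e$. This gives

$$\Big|\frac C{|P|}\mathrm{cost}(\boldsymbol\tau)-\mathbb E_p\sum_e\mathbb E_hf_e\Big(\sum_iY^p_{i,e}(h)\Big)\Big|\le\delta m,\tag{3}$$

where $h$ is uniform. Completeness follows from (2) and (3).

For soundness, fix $p$. Draw a random profile of $G$ by letting each player $i$ independently play $y^p_{i,k}$ for a uniform $k\in\mathbb Z_q$. Let $X_{i,e}$ indicate that $i$ uses $e$ in this profile. For each $k$, the event $y^p_{i,k}=k+h_{\chi(i)}$ has probability $1/q$. Hence $\mathbb E_hY^p_{i,e}(h)=\mathbb EX_{i,e}$.

Now fix $e$. The variable $Y^p_{i,e}$ vanishes unless $i$ is adjacent to $e$, and it depends only on $h_{\chi(i)}$. The players adjacent to $e$ have distinct colors, so these variables are independent. Claim 2.1 yields

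$$\sum_e\mathbb E_hf_e\Big(\sum_iY^p_{i,e}(h)\Big)\ge\mathbb E\sum_ef_e\Big(\sum_iX_{i,e}\Big)\ge\mathrm{OPT}(G).$$

Averaging over $p$ and using (3) proves soundness. ∎

**Proof of Lemma 3.5.** The line of type $j$ through $(p_1,p_2,p_3)$ is determined by the pair $(p_2-jp_1,\ p_3-j^2p_1)$. This pair takes at most $2rL\cdot2r^2L$ values. Thus $|\Lambda|\le4r^4L^2$, whereas $|P|=r^3L^3$.

Let $w=(i,\lambda)$, where $\lambda$ has type $j$, and consider a directed path from $s_w$ to $t_w$. If it is a single connector, it is a lane. Otherwise it alternates between connectors and resource arcs. Let these resources be $\xi_1,\dots,\xi_k$, lying over points $p^1,\dots,p^k$. The first and last connectors are owned by $w$, so $p^1,p^k\in\lambda$.

Let $j_l$ be the type of the line of the player who owns the connector from $\xi_l$ to $\xi_{l+1}$. Then $p^{l+1}-p^l=a_l(1,j_l,j_l^2)$ for some $a_l>0$. The linear form $j^2p_1-2jp_2+p_3$ is constant on $\lambda$. Evaluating it on $p^k-p^1$ gives

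$$0=\sum_{l<k}a_l(j_l-j)^2,$$

so $j_l=j$ for every $l$.

Suppose inductively that the path reaches $\xi_l$, with $l<k$, along a lane of $w$. The owner of the next connector lies over the line of type $j$ through $p^l$, which is $\lambda$. By (L3) that owner is $w$, and by (L1) the connector continues the same lane. The last connector also continues this lane, by (L1). ∎

**Proof of Theorem 1.4.** Use injective colorings, so that $A=n$, $C=m$, and $r=nq$. Take the grid arrangement with

$$L=4r\big\lceil(rm^2/\epsilon)^2\ln(8qm)\big\rceil$$

and a uniformly random table. Output $\gamma=C/|P|$ and the lane network, with free connectors and with cost function $f_e$ on the arc of $(e,p)$. The size is polynomial, and the graph does not depend on the cost functions. By Lemma 3.5,

$$\mathrm{OPT}(\mathcal N)=\mathrm{OPT}(G^T)\qquad\text{and}\qquad\mathrm{cong}(\mathcal N)=\max\{1,\mathrm{cong}(G^T)\}.$$

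*Part 1.* Let $Z=\mathrm{OPT}(G)$. If $Z=0$, the diagonal of an optimal profile has cost zero, so assume $Z>0$. For the analysis only, define $\tilde f_e$ by replacing each increment of $f_e$ by its minimum with $Z$, and call the resulting game $\tilde G$. Each $\tilde f_e$ is a cost function with $\tilde f_e\le f_e$ and $\tilde f_e(r)\le rZ$.

For every $x$, either $\tilde f_e(x)=f_e(x)$ or $\tilde f_e(x)\ge Z$. The former holds whenever $f_e(x)\le Z$. It follows that $\mathrm{OPT}(\tilde G)=Z$.

Apply Lemma 3.3 to the at most $m$ tests of $\tilde G$, with $M=rZ$ and $\delta=\epsilon Z/m$. Our choice of $L$ ensures (1). With probability at least $9/10$, Lemma 3.4 then gives

$$\gamma\,\mathrm{OPT}(G^T)\ge\gamma\,\mathrm{OPT}(\tilde G^T)\ge(1-\epsilon)Z.$$

For the upper bound, take an optimal profile of $G$. Its loads satisfy $f_e(x_e)\le Z$, and its diagonal has the same loads. The diagonal therefore has the same cost in $G^T$ as in $\tilde G^T$. By completeness, on the same event, $\gamma\,\mathrm{OPT}(G^T)\le(1+\epsilon)Z$.

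*Part 2.* Diagonals show that $\mathrm{cong}(G^T)\le\mathrm{cong}(G)$ for every table. Suppose $c:=\mathrm{cong}(G)\ge2$, since otherwise we are done. Give every resource the cost function $\max\{0,x-c+1\}$. The optimum of $G$ is then positive. By Part 1, so is the optimum of $G^T$, with probability at least $9/10$. This means that every profile of $G^T$ has a load of at least $c$. ∎

**Proof of Lemma 3.6.** Free groups are residually finite. Hence there is a finite group $H$ with elements $a_{j,t}$, for $j\in[r]$ and $t\in[L]$, such that no nonempty reduced word of length at most $g$ in these letters and their inverses equals the identity. For each $y\in H$, let

$$\{(t,\,y\,a_{j,t}):t\in[L]\}$$

be a line of type $j$. The lines of each type partition $[L]\times H$.

Label the incidence between a line of type $j$ and a point with first coordinate $t$ by the letter $a_{j,t}$. Distinct incidences at a common point or line have distinct letters. Traverse a cycle, reading $a_{j,t}$ when moving from a line to a point and $a_{j,t}^{-1}$ when moving from a point to a line. The resulting word is reduced and equals the identity. The cycle therefore has length greater than $g$.

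The map $(i,\lambda)\mapsto\lambda$, $(e,p)\mapsto p$ is a homomorphism from the incidence graph of $G^T$ to that of the arrangement. By (L2) and (L3), it is injective on every neighborhood. It thus sends a cycle to a closed non-backtracking walk of the same length, and such a walk contains a cycle. ∎

**Proof of Lemma 3.7.** Suppose that $W$ contains more than $LK'$ connectors. Then $\nu(W)/K'>L$. Every strategy has at most $L$ resources by (L2), so any strategy will do.

Suppose now that $W$ contains at most $LK'$ connectors. Let $\Gamma$ be the incidence graph of $G^T$. Map the terminals of each player to that player, and map $\xi^-$ and $\xi^+$ to $\xi$. A connector owned by $w'$ then corresponds to a walk in $\Gamma$:

- a connector between resources $\xi$ and $\xi'$ corresponds to the walk $\xi,w',\xi'$;
- a connector between a terminal and $\xi$ corresponds to the edge $w'\xi$;
- a connector between two terminals corresponds to the trivial walk at $w'$.

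Concatenating these along $W$ gives a closed walk of length at most $2LK'=g$. Since $\Gamma$ has girth greater than $g$, the edges of this walk form a tree. Each of them is therefore traversed an even number of times.

By (L1), an edge $w'\xi$ of $\Gamma$ arises from exactly two connectors: those just before and just after $\xi$ on the unique lane of $w'$ through $\xi$. So $W$ contains both or neither. Applying this along a lane, we conclude:

$$\text{for every lane, }W\text{ contains all of its connectors or none of them.}\tag{4}$$

In particular, $W$ contains all connectors of the lane of $w$ on which it starts. We choose the strategy of this lane.

Let $\xi$ be a resource of this strategy that $W$ does not traverse. The path contains the connector of $w$ at $\xi^-$, and it has a second edge at $\xi^-$. That edge lies on a connector owned by a player $w_\xi\ne w$ adjacent to $\xi$. By (4), $W$ contains the first connector of a lane of $w_\xi$, which has $K'$ edges. Distinct resources $\xi$ give distinct players $w_\xi$, because $\Gamma$ has no $4$-cycle. Hence there are at most $\nu(W)/K'$ such resources.

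Finally, let $W$ be a directed path. The first coordinates of its points strictly increase, so it has at most $L+1\le LK'$ connectors, and (4) applies. Sources have no incoming arcs, so $W$ contains the first connector of only one lane. By (4), it is that lane. ∎

**Proof of Theorem 3.8.** Delete the players adjacent to no resource, so that $n\le\Delta m$. Greedy coloring gives valid colorings with $A=C=\Delta^2$. Let $\Theta$ be the set of all $C\,2^{qA}$ tests with $\varphi=f$. Choose the following constants in order:

- $\delta=\eta/4$;
- $K=\lceil4(f(\Delta)+1)/\eta\rceil$;
- $K'=K\lceil f(r)/f(1)\rceil$;
- $L$ such that $L/r\ge(Cf(r)/\delta)^2\ln(8q|\Theta|)$ and $2f(r)qC\Delta/L\le\eta/4$;
- $g=2LK'$.

Take the arrangement of Lemma 3.6. By Lemma 3.3, some table $T$ is $\delta$-accurate for all of $\Theta$. The arrangement and the table depend only on $f,\Delta,q,\eta$, so they are built into the algorithm. The algorithm outputs the subdivided lane network of $G^T$ and $\gamma=C/(K|P|)$. By Lemma 3.7, every player has exactly $q$ directed paths. Every directed routing is an undirected routing of the same cost, which gives the middle inequality.

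*Lower bound.* Consider an undirected routing $(W_w)_w$, and let $x_\xi$ be the number of its paths that traverse $\xi$. Using $f(x)\ge xf(1)$ on the connectors, its cost is at least

$$K\sum_\xi f(x_\xi)+f(1)\sum_w\nu(W_w).\tag{5}$$

Let $\boldsymbol\tau$ be the profile of $G^T$ formed by the strategies from Lemma 3.7, and let $x'_\xi$ be its loads. If $x'_\xi>x_\xi$, then some player's strategy contains $\xi$ while its path does not. This happens for at most $\sum_w\nu(W_w)/K'$ resources. Each of them has $f(x'_\xi)\le f(r)$ by (L3). Therefore

$$K\,\mathrm{cost}(\boldsymbol\tau)\le K\sum_\xi f(x_\xi)+\frac{Kf(r)}{K'}\sum_w\nu(W_w).$$

By the choice of $K'$, the right-hand side is at most (5). Thus $\mathrm{OPT}(\overline{\mathcal N})\ge K\,\mathrm{OPT}(G^T)$, and Lemma 3.4 gives $\gamma\,\mathrm{OPT}(\overline{\mathcal N})\ge\mathrm{OPT}(G)-\delta m$.

*Upper bound.* The lift has $n'=nq|P|/L$ players. Route them along the lanes of an optimal profile of $G^T$, whose loads we denote by $x_\xi$. A lane with $k$ resources has $K'+k$ connector edges, and each carries load one. Since $K'f(1)\le2Kf(r)$, the cost of this routing is

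$$K\,\mathrm{OPT}(G^T)+f(1)\Big(\sum_\xi x_\xi+K'n'\Big)\le(K+1)\,\mathrm{OPT}(G^T)+2Kf(r)\,n'.$$

Now use Lemma 3.4, together with $\mathrm{OPT}(G)\le f(\Delta)m$ and $n\le\Delta m$:

$$\gamma\,\mathrm{OPT}(\mathcal N)\le\Big(1+\frac1K\Big)(\mathrm{OPT}(G)+\delta m)+\frac{2f(r)qCn}{L}\le\mathrm{OPT}(G)+\frac{3\eta}4m.\qquad∎$$

### A.3 Proofs from Section 4

**Proof of Lemma 4.1.** The label cover degrees and the alphabet size are constants, so each right vertex gives rise to a constant number of resources. Each resource is adjacent to at most $k$ players. A player $(u,j)$ is adjacent only to resources of right neighbors of $u$. This proves the bounds on size and degree.

Suppose a labeling satisfies all constraints, and let each $(u,j)$ play the label of $u$. Consider a resource of a right vertex with label $y$. The player in slot $j$ uses it exactly when $\omega_{b_j}(y)=d_j$. For each $b\in[x]$, this holds for exactly one slot with $b_j=b$. The load is therefore $x$.

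Suppose instead that the value is at most $\delta$. Fix a profile and draw a uniformly random resource. By right-regularity, $v$ is uniform, and given $v$ the constraints $\pi_j$ are independent and uniform. By Lemma 2.5, the $k$ projected symbols are distinct with probability at least $1-2k^2\delta$. Condition on any $v,\pi_1,\dots,\pi_k$ for which this holds. The functions $\omega_b$ are uniform, so the $k$ players use the resource independently, each with probability $1/D$. The load then has distribution $\mathrm{Bin}(xD,1/D)$. ∎

**Proof of Theorem 1.1.** Choose $\rho'$ with $\rho<\rho'<\rho_f$, and $x$ with $\mathbb Ef(\mathrm{Poi}(x))>\rho'f(x)$. By the Poisson limit theorem and Fatou's lemma, some $D$ satisfies $\mathbb Ef(\mathrm{Bin}(xD,1/D))>\rho'f(x)$.

For a small enough constant $\delta$, Theorem 2.3 and Lemma 4.1 show that it is NP-hard to distinguish $\mathrm{OPT}(G)\le f(x)m$ from $\mathrm{OPT}(G)\ge\rho'f(x)m$. These games have bounded degree and a bounded number of strategies per player. Apply Theorem 3.8 with $\eta$ so small that

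$$\rho'f(x)-\eta>\rho\,(f(x)+\eta).$$

A $\rho$-approximation for either $\mathcal N$ or $\overline{\mathcal N}$ then distinguishes the two cases. ∎

**Proof of Corollary 1.2.** The lower bounds are Theorem 1.1 for $f(x)=x^\alpha$ and $f(x)=x^{d+1}$. The upper bound for minimum-power routing is that of Makarychev and Sviridenko (2018). If $f$ is a nonzero nonnegative combination of $x,\dots,x^{d+1}$, then $\rho_f\le\max_{j\le d+1}B_j=B_{d+1}$. Proposition 2.2 thus gives the upper bound for congestion games. ∎

**Proof of Corollary 1.3.** Run the supposed algorithm on the acyclic instances of Theorem 1.1 for $f(x)=x^{d+1}$. Each player has only its $q$ lanes, so the tolled game is an explicit congestion game of polynomial size.

Jiang and Leyton-Brown (2015) compute an exact correlated equilibrium with polynomial support, in polynomial time, for any game with polynomially many players and strategies in which expected payoffs under product distributions can be computed in polynomial time. Explicit congestion games meet this condition by dynamic programming on each resource. The cheapest profile in the support has social cost at most $\rho\cdot\mathrm{OPT}$. By Theorem 1.1, this implies $\mathsf P=\mathsf{NP}$. ∎

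**Proof of Lemma 4.2.** Since $c\log c\le\log N_0$, the number of resources is at most $|V|\,Q^4c^{2c}\le256N_0^7$. There are at most $cN_0$ players, each with at most $N_0$ strategies.

Suppose a labeling satisfies all constraints, and let each $(u,j)$ play the label of $u$. Consider a resource of a right vertex with label $y$. The player in slot $j$ uses it only if $\phi'(y)\bmod c^2=y_j$. The $y_j$ are distinct, so the load is at most one.

Suppose instead that the value is at most $\delta=(\log N_0)^{-3}$, and fix a profile. We use two elementary facts. The values of a uniform map in $\mathcal H$ at two distinct arguments are independent and uniform. For $b\le Q$, each residue modulo $b$ has at most $2Q/b$ representatives in $\{0,\dots,Q-1\}$.

For uniform $\phi$, the constraints $\pi_1,\dots,\pi_c$ therefore satisfy the hypothesis of Lemma 2.5. Since $2c^2\delta<1$, there are $v$ and $\phi$ for which the $c$ projected symbols $z_1,\dots,z_c$ are distinct.

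For uniform $\phi'$ and $j\ne l$, we have $\phi'(z_j)\equiv\phi'(z_l)\pmod{c^2}$ with probability at most $2/c^2$. Since $\binom c2\cdot2/c^2<1$, some $\phi'$ makes the residues $y_j:=\phi'(z_j)\bmod c^2$ pairwise distinct. The resource $(v;\phi,\phi';y_1,\dots,y_c)$ is then used by the $c$ distinct players $(u(\pi_j),j)$. ∎

**Proof of Theorem 1.5.** Apply Theorem 1.4 with $\epsilon=1/2$ to the game of Lemma 4.2. The network has $N\le N_0^{O(1)}$ vertices. Hence $\beta\log N/\log\log N<c$ for a small enough absolute constant $\beta>0$.

If the label cover instance has value $1$, the minimum congestion is $1$ for every outcome of the reduction. If its value is at most $(\log N_0)^{-3}$, the minimum congestion is at least $c$ with probability at least $9/10$.

A deterministic algorithm with the stated ratio therefore gives $\mathsf{NP}\subseteq\mathsf{coRP}$. Taking complements yields $\mathsf{coNP}\subseteq\mathsf{RP}\subseteq\mathsf{NP}$, so $\mathsf{NP}=\mathsf{coNP}=\mathsf{RP}=\mathsf{coRP}=\mathsf{ZPP}$. A randomized algorithm with this ratio gives $\mathsf{NP}\subseteq\mathsf{BPP}$ in the same way. ∎
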